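\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\tB}{\widetilde B}

\begin{document}

\title{Kernels of Elliptic Operators on Nilpotent Coverings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the finitely generated virtually nilpotent groups for which the Atiyah conjecture and L\"uck's approximation theorem extend from Betti numbers to kernels of arbitrary elliptic operators. They are exactly the virtually abelian ones. For each of the remaining groups, starting with the Heisenberg group, we construct eigenspaces of Laplace--Beltrami operators whose von Neumann dimensions fill an interval, while their normalized dimensions on the finite normal quotient coverings all equal one fixed integer. We also obtain counterexamples on universal coverings.
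\end{abstract}

\maketitle

\section{Introduction}

The $L^2$-kernel of an elliptic operator is the space of its square integrable solutions on a normal covering of a closed manifold. Atiyah \cite{At} showed that this space has finite von Neumann dimension over the deck group. These dimensions include the $L^2$-Betti numbers, the $L^2$-Hodge numbers and the jumps of the integrated density of states of a periodic operator. See \cite{Lu02} for the topological theory and \cite{KOS,LPPV} for the spectral one.

Let $\Gamma$ be a finitely generated group. A {\it $\Gamma$-covering} is a connected normal covering $\widehat M\to M$ of a closed manifold, with deck group $\Gamma$. Given an elliptic differential operator $D$ on $M$ and a normal subgroup $N$ of $\Gamma$, let $D_N$ be the lift of $D$ to $M_N:=N\backslash\widehat M$ and put
$$
\nu_N(D):=\dim_{\Gamma/N}\ker_{L^2}D_N,\qquad \nu(D):=\nu_{\{1\}}(D).
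$$
When $N$ has finite index, $\nu_N(D)$ is the ordinary dimension of the kernel divided by $[\Gamma:N]$. A {\it tower} is a decreasing sequence $(N_i)$ of normal subgroups of finite index with trivial intersection. There are two basic questions about these numbers.
\begin{enumerate}
\item[(A)] Is $\nu(D)$ rational?
\item[(L)] Does $\nu_{N_i}(D)$ converge to $\nu(D)$ along every tower?
\end{enumerate}

For the Hodge Laplacian, (A) is the question of \cite[p.~72]{At} that led to the Atiyah conjecture, and (L) is answered by L\"uck's theorem \cite{Lu94}. In general, (L) asks whether Kazhdan's inequality $\limsup_i\nu_{N_i}(D)\le\nu(D)$ is an equality. It is the version for elliptic operators of the Approximation Problem in the introduction of \cite{Lu16}. For the Laplace--Beltrami operator, Donnelly \cite{Do} proved convergence of the normalized eigenvalue counting functions along towers at the continuity points of the limit, and (L) concerns the jumps.

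Much is known about the corresponding questions for matrices over the group ring $\CC\Gamma$. Irrational kernel dimensions were found by Austin \cite{Au}, Grabowski \cite{Gr} and Pichot, Schick and \.Zuk \cite{PSZ}, for groups with arbitrarily large finite subgroups. On the other hand, if $\Gamma$ is virtually nilpotent both answers are positive, by theorems of Linnell \cite{Li} and Elek \cite{El}. Kammeyer \cite{Ka} has recently shown that the approximation of determinants fails over the Heisenberg group, but kernel dimensions over this group are covered by the theorems just quoted.

A general elliptic operator has no combinatorial model, so these results do not apply to it. When $\Gamma$ is virtually abelian, Floquet theory represents the operator as an analytic family of Fredholm operators, and (A) and (L) follow. We know of no published answer to either question for any other nilpotent group. In this paper we answer them for all such groups.

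\begin{theorem}\label{thm:main}
Let $\Gamma$ be a finitely generated virtually nilpotent group. These conditions are equivalent:
\begin{enumerate}[\rm(i)]
\item $\Gamma$ is virtually abelian.
\item $\nu(D)$ is rational for every $\Gamma$-covering and every elliptic operator $D$.
\item $\nu_{N_i}(D)\to\nu(D)$ for every $\Gamma$-covering, every elliptic operator $D$ and every tower $(N_i)$.
\end{enumerate}
The equivalence persists if {\rm(ii)} and {\rm(iii)} are required only for the operators $\Delta-\lambda$, where $\Delta$ is a Laplace--Beltrami operator on functions. It also persists if they are required only for universal coverings.
\end{theorem}

The counterexamples come from a realization theorem that does not need nilpotency. It applies to any group with a {\it compressible} element (see Definition \ref{def:compressible}), such as the central generator of a Heisenberg subgroup or an exponentially distorted element. Let $\T$ be the unit circle. Given $z\in\Gamma$, we write $\mu_N$ for the uniform probability on the $n$-th roots of unity if $zN$ has finite order $n$, and for the Haar probability of $\T$ otherwise.

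\begin{theorem}\label{thm:realization}
Let $z$ be a compressible element of a finitely generated group $\Gamma$. In each of the following cases there is a $\Gamma$-covering $\widehat M\to M$ such that the assertion holds for every closed set $E\subset\T$.
\begin{enumerate}[\rm(a)]
\item There is an operator $D$ of Dirac type on $M$ with $\nu_N(D)=1+\mu_N(E)$ for every normal subgroup $N$.
\item There are a Riemannian metric on $M$ and $\lambda>0$ such that
$$\nu_N(\Delta-\lambda)=c\,(1+\mu_N(E))$$
whenever $N$ is trivial or of finite index. Here $c$ is a positive integer independent of $E$.
\item If $\Gamma$ is finitely presented, $\widehat M$ can be taken simply connected, and there is a self-adjoint elliptic operator $D$ on $M$ with $\nu_N(D)=2(1+\mu_N(E))$ for every normal subgroup $N$.
\end{enumerate}
\end{theorem}

The plan is to make an elliptic operator reproduce the convolution operator $\sum_m f_mz^m$, where $f$ is a function on $\T$ that vanishes exactly on $E$. We work on a torus bundle whose Fourier modes keep track of the sheet of the covering. This allows us to prescribe the coefficients $f_m$ one at a time, provided that they decay fast enough.

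The main difficulty is the rate of this decay. If the modes store $z^m$ as an integer matrix, then $f_m$ has to decay exponentially, so $f$ is analytic and nothing is gained. We store the entries of the matrix in positional notation instead, with a base that is itself part of the data. Carrying a digit and changing the base are affine maps of a lattice, so they can serve as monodromies of the bundle. The required decay then drops to $\exp(-|m|^\beta)$ with $\beta<1$, which is compatible with any closed zero set.

Several ingredients have predecessors. Encoding a computation in an operator in order to control its kernel is the idea behind \cite{Au,Gr}. The separation of variables on a torus bundle is familiar from Sol-manifolds \cite{BDV}. The passage from Dirac operators to scalar Laplacians on principal bundles adapts a construction of Kobayashi, Ono and Sunada \cite{KOS}.

We now describe the contents. Section \ref{sec:coverings} recalls the facts on coverings that we use and treats virtually abelian groups. Compressible elements and the associated lattice actions are introduced in Section \ref{sec:compressible}. In Section \ref{sec:bundles} we build the torus bundle and compute the lowest eigenspaces of two twisted Laplacians on it. Section \ref{sec:kernels} contains the proof of Theorem \ref{thm:realization}, from which Theorem \ref{thm:main} is deduced.

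\section{Coverings and $L^2$-kernels}\label{sec:coverings}

All manifolds, bundles and coefficients are smooth. Metrics and measures on a covering are lifted from the base, and kernels are always taken in $L^2$. The letter $C$ denotes constants that may change from line to line.

Since the base is compact, local elliptic estimates are uniform on $M_N$. Thus, if $D$ has order $k$ and injective principal symbol, $u\in L^2$ and $D_Nu\in H^s$ with $s\geq0$, then $u\in H^{s+k}$. In particular, $\ker D_N$ lies in every Sobolev space, integration by parts is valid on it, and $\ker D_N^*D_N=\ker D_N$. Formally self-adjoint elliptic operators are essentially self-adjoint on $M_N$ (see \cite{At}). We say that a first order operator $D$ is of {\it Dirac type} if $D^*D$ has principal symbol $|\zeta|^2\,\mathrm{Id}$ for some Riemannian metric.

For a countable group $G$, the dimension $\dim_G$ is additive on short exact sequences of Hilbert $G$-modules and bounded equivariant maps. If $V\subset\ell^2(G)$ is closed and left invariant, then $\dim_GV=\langle P_V\delta_1,\delta_1\rangle$, where $P_V$ is the orthogonal projection. We refer to \cite[Section 1.1]{Lu02}.

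The next result is a standard consequence of Floquet theory \cite{Ku}.

\begin{proposition}\label{prop:abelian}
Let $\Gamma$ have a free abelian subgroup of finite index $q$. Then, for every $\Gamma$-covering and every elliptic operator $D$, we have $q\,\nu(D)\in\Z$ and $\nu_{N_i}(D)\to\nu(D)$ along every tower.
\end{proposition}

\begin{proof}
Passing to a subgroup of index $q$ multiplies dimensions by $q$. Suppose first that $\Gamma=\Z^d$. The lift of $D$ is the direct integral of the operators $D_\theta$ on $M$ obtained by twisting with the characters $\theta\in\T^d$. They form an analytic Fredholm family. Hence $k(\theta):=\dim\ker D_\theta$ is bounded, and equals an integer $k_0$ outside a closed null set. It follows that $\nu(D)=k_0$. Moreover, $\nu_{N_i}(D)$ is the average of $k$ over the annihilator of $N_i$. These annihilators equidistribute in $\T^d$, so the averages converge to $k_0$.

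To finish, it is enough to show that in the general case some $N_i$ is free abelian. Let $\Gamma_0$ be a normal free abelian subgroup of finite index and $Z$ its centralizer. For $g\notin Z$, the group $[g,\Gamma_0]$ is nontrivial, depends only on $gZ$, and lies in $N_i$ whenever $g$ does. Therefore $N_i\subset Z$ for large $i$. By Schur's theorem $[Z,Z]$ is finite, so $Z$ has a finite normal subgroup with free abelian quotient. For large $i$, the group $N_i$ meets this finite subgroup trivially.
\end{proof}

We will also need the classical construction of non-quasi-analytic functions \cite{In}.

\begin{lemma}\label{lem:gevrey}
Let $0<\beta<1$ and let $E\subset\T$ be closed. There is a function $f(\zeta)=\sum_{m\in\Z}f_m\zeta^m$ on $\T$ with zero set $E$ and $|f_m|\le\exp(-|m|^\beta)$.
\end{lemma}

\begin{proof}
Fix $\beta<\beta'<1$. Consider the infinite convolution of the uniform probabilities on the arcs $\{e^{it}:|t|\le\varepsilon j^{-1/\beta'}\}$, $j\ge1$. It is supported in an arc of length $C\varepsilon$. In the product giving its $m$-th Fourier coefficient, at least $\lfloor(\varepsilon|m|/2)^{\beta'}\rfloor$ factors have modulus at most $1/2$. So it has a continuous nonnegative density whose coefficients are $O(\exp(-|m|^\beta))$.

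By rotating such densities and multiplying them by positive constants, we get countably many nonnegative functions $\phi_i$, $i\ge1$, with coefficients bounded by $\exp(-|m|^\beta)$, whose positivity sets have union $\T\setminus E$. Take $f=\sum_i2^{-i}\phi_i$.
\end{proof}

\section{Compressible elements}\label{sec:compressible}

The purpose of this section is to encode the powers of $z$ by lattice vectors that can be reached along short paths of small vectors. For a vector or a matrix, $|\cdot|$ denotes the largest modulus of an entry.

\begin{definition}\label{def:compressible}
An element $z\in\Gamma$ of infinite order is {\it compressible} if there are generators $g_1,\dots,g_r$ of $\Gamma$ and constants $0<\delta<1$ and $C$ such that every power of $z$ can be written as $z^m=g_{i_l}^{n_l}\cdots g_{i_1}^{n_1}$ with
\begin{equation}\label{eq:compressible}
\sum_{j=1}^l|n_j|\le C|m|^\delta,\qquad \sum_{j=1}^l\log(2+|n_j|)\le C\log(2+|m|).
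\end{equation}
\end{definition}

\begin{example}\label{ex:heisenberg}
Suppose that $z=[x,y]$ has infinite order and commutes with $x$ and $y$. Include $x$ and $y$ among the generators. For $m\neq0$ put $u=\lceil|m|^{1/2}\rceil$ and write $m=uv+w$ with $|v|,|w|\le u$. Then $z^m=[x^u,y^v][x^w,y]$, so $z$ is compressible with $\delta=1/2$.
\end{example}

\begin{example}\label{ex:exponential}
If $z$ has infinite order and the word length of $z^m$ is $O(\log(2+|m|))$, then $z$ is compressible: take all $n_j=\pm1$. Such elements exist in lattices of Sol and in the Baumslag--Solitar groups $BS(1,n)$, $n\ge2$.
\end{example}

\begin{proposition}\label{prop:register}
Let $z\in\Gamma$ be compressible. There exist a free group $F$ with a finite basis, a surjective homomorphism $p:F\to\Gamma$, a linear action of $F$ on a lattice $\Lambda=\Z^d$, a primitive vector $\xi_0\in\Lambda$ and $0<\alpha<1$ with the following properties:
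\begin{enumerate}[\rm(i)]
\item The orbit $\cO:=F\xi_0$ is contained in $\xi_0+3\Lambda$.
\item The stabilizer $S$ of $\xi_0$ is contained in $\ker p$.
\item For each $m\in\Z$ there is a word $\gamma_m=s_\ell\cdots s_1$ in the basis elements and their inverses such that $p(\gamma_m)=z^m$ and
\begin{equation}\label{eq:cost}
\sum_{j=0}^{\ell}|s_j\cdots s_1\xi_0|\le C(1+|m|)^\alpha .
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
The matrices $\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$ freely generate a free group, by Sanov's theorem. Hence so do the unipotent matrices
$$
\rho_i=\begin{pmatrix}1&2i\\0&1\end{pmatrix}\begin{pmatrix}1&0\\2&1\end{pmatrix}\begin{pmatrix}1&-2i\\0&1\end{pmatrix},\qquad i=1,\dots,r.
$$
Replace each $g_i$ by $\rho_i$ in the word for $z^m$ of Definition \ref{def:compressible}, and multiply it out one letter at a time, starting from the right. Since $|\rho_i^n|\le C(1+|n|)$, the second inequality in \eqref{eq:compressible} gives $h>0$ such that
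\begin{equation}\label{eq:partial}
\text{every partial product has norm at most }(2+|m|)^h .
\end{equation}
Fix an integer $k\ge1$ so large that $\alpha:=\delta+2h/k<1$.

Let $W$ be the lattice of pairs $(b,P)$, where $b\in\Z$ and $P(t)=\sum_{j=0}^kP_jt^j$ with $P_j\in M_2(\Z)$. We call $P(b)$ the {\it value} of the pair. Consider the following affine bijections of $W$:
\begin{align*}
\mathsf m_i(b,P)&=(b,\rho_iP), && 1\le i\le r,\\
\mathsf r(b,P)&=(b+1,P(t-1)),\\
\mathsf c_{j,e}(b,P)&=(b,P+(t-b)t^je), && 0\le j<k,
\end{align*}
where $e$ runs over the four matrix units. The map $\mathsf m_i$ multiplies the value by $\rho_i$. The change of base $\mathsf r$ and the carries $\mathsf c_{j,e}$ preserve it.

Let $F$ be the free group on these symbols. Define $p(\mathsf m_i)=g_i$ and $p(\mathsf r)=p(\mathsf c_{j,e})=1$, and put $w_0=(0,I)$. If $\gamma\in F$ fixes $w_0$, then the corresponding product of the $\rho_i^{\pm1}$ is the identity. By freeness, $p(\gamma)=1$.

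Set $\Lambda=\Z\oplus W$, and let the affine map $w\mapsto Aw+v$ act on $\Lambda$ by $(n,w)\mapsto(n,Aw+3nv)$. This is a linear action of $F$. The vector $\xi_0=(1,3w_0)$ is primitive and $\gamma\xi_0=(1,3\gamma w_0)$. This proves (i) and (ii).

For (iii), fix $m$ and let $b=\lceil(2+|m|)^{h/k}\rceil\ge2$. First apply $\mathsf r$ exactly $b$ times, which takes $w_0$ to $(b,I)$. Say that $(b,P)$ is {\it reduced} if $|P_j|\le b$ for all $j<k$. If a reduced pair has value of norm at most $b^k$, then
$$
|P_k|\le1+\sum_{j=0}^{k-1}b^{\,j+1-k}\le3\le2b .
$$
After applying one of the maps $\mathsf m_i^{\pm1}$ to such a pair, all coefficients have norm at most $cb$, where the integer $c$ depends only on the $\rho_i$.

We make the new pair reduced by treating $j=0,\dots,k-1$ in turn. Suppose that $|P_j|\le2cb$ when its turn comes. Each entry of $P_j$ is brought into $[-b,b]$ by at most $2c$ applications of $\mathsf c_{j,e}^{\pm1}$. These change the same entry of $P_{j+1}$ by at most $2c\le cb$, so the assumption holds for $j+1$. Altogether we use at most $8ck$ carries, and all intermediate pairs have norm at most $2cb$.

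We repeat this for each letter of the word for $z^m$, from right to left. By \eqref{eq:partial} the values stay bounded by $b^k$, so the procedure can be continued to the end. Let $\gamma_m$ be the resulting word. Then $p(\gamma_m)=z^m$, and the sum in \eqref{eq:cost} is at most $C(b^2+|m|^\delta b)\le C(1+|m|)^\alpha$.
\end{proof}

These data are fixed from now on. By (ii), the formula $\pi(\gamma\xi_0)=p(\gamma)$ defines a map $\pi:\cO\to\Gamma$. Writing $\xi_m:=\gamma_m\xi_0$, with $\gamma_0=1$, we have
\begin{equation}\label{eq:pi}
\pi(\gamma\xi)=p(\gamma)\pi(\xi),\qquad \pi(\xi_m)=z^m,\qquad |\xi_m|\le C(1+|m|)^\alpha .
\end{equation}

\section{Torus bundles and ground states}\label{sec:bundles}

Here we turn the action of Proposition \ref{prop:register} into a manifold. The first subsection constructs it, and the second one studies the bottom of the spectrum of its twisted Laplacians.

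\subsection{The manifold}
Let $B$ be a closed oriented Riemannian surface whose genus is the rank of $F$. Its fundamental group maps onto $F$, so there is an $F$-covering $\tB\to B$. Let $Y$ be the torus dual to $\Lambda$, with characters $e_\xi$, $\xi\in\Lambda$. The group $F$ acts on $Y$ in such a way that $e_{\gamma\xi}(\gamma y)=e_\xi(y)$.

Let $Y_3$ be the $3$-torsion subgroup of $Y$. The group $\Xi=(Y_3\times Y_3)\rtimes F$ acts freely, properly and cocompactly on $\tB\times Y\times Y$, where $F$ acts diagonally and $Y_3\times Y_3$ by translations. The action preserves orientation. We put
$$
M:=\Xi\backslash(\tB\times Y\times Y).
$$
This is a torus bundle over $B$, and the homomorphism $\Xi\to F\to\Gamma$ defines a $\Gamma$-covering of it.

By (i) of Proposition \ref{prop:register}, the maps $(t,t',\gamma)\mapsto e_{\xi_0}(t)$ and $(t,t',\gamma)\mapsto e_{\xi_0}(t')$ are characters of $\Xi$. They define flat Hermitian line bundles $L$ and $L'$ on $M$.

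Let $N$ be normal in $\Gamma$, and write $G=\Gamma/N$ and $F_N=p^{-1}(N)$. The sections of $L$ over $M_N$ are the functions
\begin{equation}\label{eq:fourier}
\sum_{\xi\in\xi_0+3\Lambda,\ \xi'\in3\Lambda}u_{\xi,\xi'}(x)\,e_\xi(y)\,e_{\xi'}(y')
\end{equation}
such that $u_{\gamma\xi,\gamma\xi'}(\gamma x)=u_{\xi,\xi'}(x)$ for $\gamma\in F_N$. For $L'$, the roles of $y$ and $y'$ are exchanged.

We call a smooth family $(q_x)_{x\in\tB}$ of quadratic forms on $\Lambda\otimes\R$ {\it equivariant} if $q_{\gamma x}(\gamma\xi)=q_x(\xi)$. A partition of unity gives a positive definite equivariant family $q^0$. After scaling, $q^0_x(\xi)\ge1$ for all $x$ and all $\xi\in\Lambda\setminus\{0\}$. Since $\xi_0$ is primitive, there is also a nonnegative quadratic form $q^\perp$ with $q^\perp(\xi_0)=0$ and $q^\perp\ge1$ on $\Lambda\setminus\Z\xi_0$.

Choose an open disc $U\subset\tB$ whose closure is compact and disjoint from its translates. Choose $\chi\in C_c^\infty(U)$ with $0\le\chi\le1$ and $\chi=1$ on a smaller disc $U_0$. Let $q^1$ be the equivariant family which equals $(1-\chi)q^0+\chi q^\perp$ on $U$ and $q^0$ outside $FU$. For a constant $K>0$ to be fixed below, set
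$$
q:=q^0+Kq^1 .
$$

We give $\tB\times Y\times Y$ the metric $g_B\oplus h_x\oplus h_x$, where $h_x$ is the flat metric on $Y$ with $|de_\xi|^2=q_x(\xi)$. We use the measure $dx\,dy\,dy'$, normalized so that the fibers of $M\to B$ have mass one. Both descend to $M$. Let $d$ be the exterior derivative on forms with values in $L$ or $L'$, and $d^*$ its adjoint for this metric and this measure. Denote by $H$ and $H'$ the operators $d^*d$ on sections of $L$ and $L'$. They act on the coefficient $u_{\xi,\xi'}$ as
\begin{equation}\label{eq:fiber}
\Delta_B+q_x(\xi)+q_x(\xi'),
\end{equation}
where $\Delta_B\ge0$ is the Laplacian of the surface.

\subsection{Ground states}
Consider the operator $\Delta_B+q_x(\xi_0)$ on the connected surface $S\backslash\tB$. Its potential is proper. Indeed, if $x$ lies in a compact set and $q_{\gamma x}(\xi_0)=q_x(\gamma^{-1}\xi_0)$ is bounded, then there are finitely many possibilities for $\gamma^{-1}\xi_0$, and so for the coset $S\gamma$. Therefore the spectrum is discrete, and the lowest eigenvalue $\lambda_0\ge1$ is simple, with a positive normalized eigenfunction $\psi$.

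On $U_0$ the potential does not depend on $K$. A test function supported there bounds $\lambda_0$ independently of $K$, so we can fix $K$ with $K\ge\lambda_0+1$.

For $\xi=\gamma\xi_0\in\cO$ define a function on $\tB$ by $\psi_\xi(x):=\psi(\gamma^{-1}x)$. Then
\begin{equation}\label{eq:psi}
(\Delta_B+q_x(\xi))\psi_\xi=\lambda_0\psi_\xi,\qquad \psi_{\gamma\xi}(\gamma x)=\psi_\xi(x)\quad(\gamma\in F).
\end{equation}

\begin{proposition}\label{prop:ground}
For every normal subgroup $N$, the number $\lambda_0$ is an isolated point of the spectra of $H_N$ and $H'_N$. The corresponding eigenspaces have the orthonormal bases
$$
\varphi_g=\sum_{\xi\in\cO,\ \pi(\xi)N=g}\psi_\xi(x)e_\xi(y),\qquad
\varphi'_g=\sum_{\xi\in\cO,\ \pi(\xi)N=g}\psi_\xi(x)e_\xi(y'),\qquad g\in G .
$$
These bases identify both eigenspaces equivariantly with $\ell^2(G)$.
\end{proposition}

\begin{proof}
By symmetry we only consider $H_N$. It is an orthogonal sum indexed by the $F_N$-orbits of the pairs $(\xi,\xi')$ in \eqref{eq:fourier}. Each summand is the operator \eqref{eq:fiber} on $\Sigma\backslash\tB$, where $\Sigma$ is the stabilizer of the pair in $F_N$.

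Suppose that $\xi\in\cO$ and $\xi'=0$. The stabilizer of $\xi$ in $F$ is conjugate to $S$, so it lies in $\ker p\subset F_N$. The summand is thus a copy of $\Delta_B+q_x(\xi_0)$ on $S\backslash\tB$. By \eqref{eq:pi}, the $F_N$-orbits in $\cO$ are the sets $\{\xi:\pi(\xi)N=g\}$. The normalized ground state of the summand indexed by $g$ is $\varphi_g$, and $G$ permutes these functions by left translation.

It remains to see that all other summands are bounded below by $\lambda_0+1$. If $\xi$ is not an integer multiple of a point of $\cO$, then $q^1_x(\xi)\ge1$ for all $x$, and the potential is at least $K$. Otherwise $\xi=j\eta$ with $\eta\in\cO$, and $j\equiv1\pmod 3$ because $\xi_0\notin3\Lambda$. Since we have excluded the case $j=1$, $\xi'=0$, either $|j|\ge2$ or $\xi'\ne0$. In both cases the potential is at least $q_x(\eta)+1$. Now $\Sigma$ fixes $\eta$, and for $u\in C_c^\infty(\Sigma\backslash\tB)$ equation \eqref{eq:psi} gives
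$$
\int|\nabla u|^2+(q_x(\eta)-\lambda_0)|u|^2=\int\psi_\eta^2\,|\nabla(u/\psi_\eta)|^2\ge0 .
$$
This proves the claim.
\end{proof}

The next estimate is the place where the bound \eqref{eq:cost} is used.

\begin{lemma}\label{lem:harnack}
For every $m\in\Z$ we have $\inf_U\psi_{\xi_m}\ge\exp(-C(1+|m|)^\alpha)$.
\end{lemma}

\begin{proof}
Take a compact connected smooth domain $\Omega\subset\tB$ containing $U$ and $s^{\pm1}U$ for every basis element $s$ of $F$. On a fixed neighborhood of $\Omega$ we have $|q_x(\xi)-\lambda_0|\le C|\xi|^2$ for all $\xi\in\cO$. Rescaling a ball of radius comparable to $1/|\xi|$ to unit size turns \eqref{eq:psi} into a uniformly elliptic equation with uniformly bounded coefficients. So the positive solution $\psi_\xi$ satisfies Harnack's inequality \cite[Theorem 8.20]{GT} on such balls, with a constant independent of $\xi$.

Any two points of $\Omega$ are joined by a chain of at most $C|\xi|$ of these balls. Hence $\inf_\Omega\psi_\xi\ge e^{-C|\xi|}\sup_\Omega\psi_\xi$. Since $\psi_{s\xi}(x)=\psi_\xi(s^{-1}x)$, we get
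$$
\inf_U\psi_{s\xi}\ge e^{-C|\xi|}\inf_U\psi_\xi
$$
whenever $s$ or $s^{-1}$ is a basis element. Iterate along the word $\gamma_m$ and apply \eqref{eq:cost}.
\end{proof}

\section{Operators with prescribed kernels}\label{sec:kernels}

Fix a closed set $E\subset\T$ and a number $\beta$ with $\alpha<\beta<1$. Let $f$ be the function given by Lemma \ref{lem:gevrey}. We first couple the two eigenspaces of Proposition \ref{prop:ground} through $f$. Then we prove the three parts of Theorem \ref{thm:realization}, and finally Theorem \ref{thm:main}.

\subsection{Coupling the ground states}
Let $R_z$ be the unitary operator on $\ell^2(G)$ given by $R_z\delta_g=\delta_{gz}$. The number $\langle R_z^m\delta_1,\delta_1\rangle$ is $1$ if $z^m\in N$ and $0$ otherwise. So the spectral measure of $R_z$ at $\delta_1$ is $\mu_N$, and
\begin{equation}\label{eq:dimf}
\dim_G\ker f(R_z)=\mu_N(E).
\end{equation}

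\begin{proposition}\label{prop:coupling}
There is a smooth bundle map $a:L\to L'$ over $M$ such that, for every normal subgroup $N$,
$$
\langle a\varphi_g,\varphi'_h\rangle=\langle f(R_z)\delta_g,\delta_h\rangle,\qquad g,h\in G .
$$
\end{proposition}

\begin{proof}
Put $b_m=\int_U\chi\,\psi_{\xi_0}\psi_{\xi_m}\,dx$. By Lemma \ref{lem:harnack} and since $\beta>\alpha$, the sequence $f_m/b_m$ decays faster than any power of $|m|$. For $\gamma\in F$ and $x\in\gamma U$ define
$$
a(x,y,y')=\chi(\gamma^{-1}x)\sum_{m\in\Z}\frac{f_m}{b_m}\,e_{-\gamma\xi_0}(y)\,e_{\gamma\xi_m}(y'),
$$
and let $a=0$ for $x\notin FU$. This function is $F$-invariant, and it is smooth by the bound on $|\xi_m|$ in \eqref{eq:pi}. As $\cO\subset\xi_0+3\Lambda$, multiplication by $a$ maps $L$ to $L'$.

The inner product is a sum, over the cosets $F_N\gamma$, of integrals over the part of $M_N$ above $\gamma U$. Integration in $y$ and $y'$ selects the mode $\gamma\xi_0$ of $\varphi_g$ and the modes $\gamma\xi_m$ of $\varphi'_h$. The first one is present for exactly one coset, namely the one with $p(\gamma)N=g$. By \eqref{eq:pi}, the mode $\gamma\xi_m$ is then present if and only if $gz^m=h$. Using \eqref{eq:psi} we obtain
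$$
\langle a\varphi_g,\varphi'_h\rangle=\sum_{m:\,gz^m=h}\frac{f_m}{b_m}\int_U\chi\,\psi_{\xi_0}\psi_{\xi_m}\,dx=\sum_{m:\,gz^m=h}f_m ,
$$
which is the required matrix coefficient.
\end{proof}

\subsection{Operators of Dirac type}
Let $\sigma=\lambda_0^{1/2}$, and let $\Pi_j$ be the projection onto forms of degree $j$. On $L$-valued forms define
$$
A:=d+d^*-\sigma(\Pi_0+\Pi_1)-i\sum_{j\ge2}\Pi_j ,
$$
and define $A'$ on $L'$-valued forms by the same formula. For a section $u$ put $Ju:=u+\sigma^{-1}du$. Since $d^2=0$,
\begin{equation}\label{eq:AJ}
AJu=A^*Ju=\sigma^{-1}(H-\lambda_0)u,
\end{equation}
and similarly for $A'$ and $H'$.

\begin{lemma}\label{lem:firstorder}
We have $\ker A_N=J\ker(H_N-\lambda_0)$ and $\ker A'_N=J\ker(H'_N-\lambda_0)$.
\end{lemma}

\begin{proof}
Let $A_N\omega=0$ and write $\omega_j=\Pi_j\omega$. The imaginary part of $\langle A_N\omega,\omega\rangle$ is $-\sum_{j\ge2}\|\omega_j\|^2$, so $\omega=\omega_0+\omega_1$. The component of degree one of the equation reads $d\omega_0=\sigma\omega_1$, that is, $\omega=J\omega_0$. Now \eqref{eq:AJ} gives both inclusions. The same argument applies to $A'$.
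\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:realization}\,{\rm(a)}]
On the bundle $\cE=\bigwedge T^*M\otimes(L\oplus L')$ consider
\begin{equation}\label{eq:D}
D=\begin{pmatrix}A&0\\ a\Pi_0&A'\end{pmatrix}.
\end{equation}
It has the principal symbol of $d+d^*$, so it is of Dirac type. By Lemma \ref{lem:firstorder}, $\ker D_N$ consists of the pairs $(Ju,\omega')$ with $u\in\ker(H_N-\lambda_0)$ and $A'_N\omega'=-au$.

We claim that the last equation has an $L^2$ solution if and only if $au$ is orthogonal to $\ker(H'_N-\lambda_0)$. The condition is necessary because $(A'_N)^*J\varphi'_h=0$. If it holds, then, $\lambda_0$ being isolated, there is a section $v$ in the domain of $H'_N$ with $(H'_N-\lambda_0)v=-\sigma au$. By \eqref{eq:AJ} we can take $\omega'=Jv$.

By Proposition \ref{prop:coupling}, the condition says that $u$, as an element of $\ell^2(G)$, lies in $\ker f(R_z)$. Hence the map $(Ju,\omega')\mapsto u$ gives an exact sequence of bounded equivariant maps
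$$
0\longrightarrow\ker A'_N\longrightarrow\ker D_N\longrightarrow\ker f(R_z)\longrightarrow0 .
$$
The first term is isomorphic to $\ell^2(G)$. By \eqref{eq:dimf}, $\nu_N(D)=1+\mu_N(E)$.
\end{proof}

Notice that $M$, its covering and the Hermitian bundle $\cE$ do not depend on $E$.

\subsection{Laplace--Beltrami operators}
Part (b) of Theorem \ref{thm:realization} follows by applying the next result to \eqref{eq:D}.

\begin{proposition}\label{prop:scalar}
Let $\widehat M\to M$ be a $\Gamma$-covering, and $D$ an operator of Dirac type on a Hermitian bundle $\cE\to M$ of rank $n\ge3$. Let $P$ be the unitary frame bundle of $\cE$, and give $P\times S^1$ the induced $\Gamma$-covering. There are a Riemannian metric on $P\times S^1$ and $\lambda>0$ such that
$$\nu_N(\Delta-\lambda)=2n\,\nu_N(D)$$
whenever $N$ is trivial or of finite index.
\end{proposition}

\begin{proof}
Take adjoints with respect to the Riemannian volume of the metric determined by $D$. Then $D^*D=\nabla^*\nabla+V$ for a unitary connection $\nabla$ and a Hermitian endomorphism $V$ of $\cE$. Indeed, for any unitary connection the first order coefficients of $D^*D-\nabla^*\nabla$ are skew-Hermitian, so they can be absorbed into the connection.

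Let $\Delta_h$ be the horizontal Laplacian of $\nabla$ on $P$. Let $\mathcal C\ge0$ be the Casimir operator of the action of $SU(n)$ on $P$, for the inner product $-\operatorname{tr}(XY)$. Let $Z_0$ and $Z_1$ be the commuting vertical vector fields that generate the gauge transformations $e^{it}$ and $e^{itV}$. For $\kappa>0$ put
$$
\mathcal L=\Delta_h-Z_0Z_1+\kappa(\mathcal C-\sqrt2\,Z_0^2).
$$
This operator is real and annihilates constants. It is symmetric for the measure $dm$ given by the volume of $M$ and the Haar measure of the fibers. For large $\kappa$ its principal symbol is positive definite and defines a metric $g_P$. Then $\mathcal L$ is the operator of the form $\int|du|^2_{g_P}\,dm$, because the difference of the two is a symmetric real vector field, hence zero.

By the Peter--Weyl theorem, $L^2(P_N)$ is the sum, over the irreducible representations $\tau$ of $U(n)$, of $\dim\tau$ copies of $L^2(M_N,\cE_\tau)$, where $\cE_\tau$ is the associated bundle. Define the integer $\ell_\tau$ by $\tau(e^{it})=e^{i\ell_\tau t}$. On these summands $\mathcal L$ acts as
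$$
H_\tau+\kappa e_\tau,\qquad H_\tau:=\nabla^*\nabla+\ell_\tau\,d\tau(V),\qquad e_\tau:=c_\tau+\sqrt2\,\ell_\tau^2 .
$$
Here $d\tau$ is the complexified differential, and $c_\tau$ is the Casimir eigenvalue, which is rational. For the standard representation $H_\tau=D^*D$, and for its dual $H_\tau$ is the complex conjugate of $D^*D$. These two representations have the same value $e$ of $e_\tau$.

No other representation has $e_\tau=e$. In fact, equality forces $\ell_\tau=\pm1$ and $c_\tau=(n^2-1)/n$. The Casimir eigenvalue increases strictly when a fundamental weight is added to the highest weight, and it is $j(n-j)(n+1)/n$ at the $j$-th fundamental weight. So the restriction of $\tau$ to $SU(n)$ is standard or dual, with $\ell_\tau\equiv1$ or $-1\pmod n$ respectively. Since $n\ge3$, this determines the sign of $\ell_\tau$.

There are countably many pairs $(\tau,N)$ under consideration, and each $(H_\tau)_N$ has countably many eigenvalues, which do not depend on $\kappa$. We can therefore choose a large $\kappa$ such that $\kappa(e-e_\tau)$ is not an eigenvalue of $(H_\tau)_N$ for any such pair with $e_\tau\ne e$. With $\lambda=\kappa e$ we obtain $\nu_N(\mathcal L-\lambda)=2n\,\nu_N(D)$.

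Finally, write the volume of $g_P$ as $v\,dm$, and give $P\times S^1$ the metric $g_P+\varepsilon^2v^{-2}dt^2$. Its volume is $\varepsilon\,dm\,dt$, so its Laplace--Beltrami operator is $\Delta=\mathcal L-\varepsilon^{-2}v^2\partial_t^2$. If $\varepsilon^{-2}\min v^2>\lambda$, the nonconstant Fourier modes in $t$ have spectrum above $\lambda$. Thus $\nu_N(\Delta-\lambda)=\nu_N(\mathcal L-\lambda)$.
\end{proof}

\subsection{Universal coverings}
To prove part (c) we modify the fundamental group by surgery. For this we replace $D$ by a system whose solutions are determined near a submanifold of codimension two. The system is modeled on the Koszul resolution of a point in $\CC$, with mixed orders in the sense of Douglis and Nirenberg.

\begin{proposition}\label{prop:universal}
Let $\Gamma$ be finitely presented, and let $\widehat M\to M$ be a $\Gamma$-covering with $M$ oriented and $\dim M\ge2$. There is a closed manifold $X$ with $\pi_1(X)=\Gamma$ and the following property. For every first order elliptic operator $D$ on a Hermitian bundle $\cE\to M$, there is a self-adjoint elliptic operator $\widetilde D$ on $X$ such that $\nu_N(\widetilde D)=2\nu_N(D)$ for all normal subgroups $N$.
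\end{proposition}

\begin{proof}
Choose a smooth function $w:S^2\to\CC$ that vanishes only at the two poles, is a coordinate on a disc around each pole, and equals $1$ on a third disc $O$. Such a function is obtained by modifying $x_1+ix_2$ near $(1,0,0)$.

The kernel of $\pi_1(M\times S^2)\to\Gamma$ is normally generated by finitely many elements. Represent them by disjoint embedded circles in $M\times O$, and let $X$ be the result of surgery on these circles. Then $\pi_1(X)=\Gamma$. Over the product of $M$ with a polar disc, the covering $X_N$ is the product of $M_N$ with that disc. The pullback of $\cE$ is trivial near the circles, so it extends to $X$. We extend $w$ by $1$.

Let $\eta,\eta'$ be real cutoff functions supported in the polar discs and equal to $1$ near the poles, with $\eta=1$ near the support of $\eta'$. Define operators on $X$ by
$$
\mathcal Au=\eta\,(Du,\partial_{\bar w}u),\qquad \mathcal A'(v_1,v_2)=\eta'\,(\partial_{\bar w}v_1-Dv_2).
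$$
They commute with multiplication by $w$, and $\mathcal A'\mathcal A=0$. On $X_N$ consider
\begin{align*}
\mathcal Z&=\{(u,v)\in H^2(\cE)\oplus H^1(\cE\oplus\cE):\ \mathcal Au=wv,\ \mathcal A'v=0\},\\
\mathcal B&=\{(ws,\mathcal As):\ s\in H^2(\cE)\}\subset\mathcal Z .
\end{align*}

We claim that restriction of $u$ to the two poles maps $\mathcal Z$ onto $\ker D_N\oplus\ker D_N$, with kernel $\mathcal B$. By the Sobolev embedding, on each polar disc $u$ is a $\frac12$-H\"older function of $w$ with values in $L^2(M_N,\cE)$. So restriction is bounded and vanishes on $\mathcal B$.

If $\phi$ is a test section on $M_N$, then $\langle u(w),D^*\phi\rangle/w=\langle v_1(w),\phi\rangle$ is square integrable near $w=0$. This forces $\langle u(0),D^*\phi\rangle=0$, and hence $u(0)\in\ker D_N$. Conversely, given $u_0\in\ker D_N$, take $u=\eta'u_0$ on one polar disc and $u=0$ elsewhere. Then $\mathcal Au$ vanishes near the poles and $(u,\mathcal Au/w)\in\mathcal Z$. This proves surjectivity.

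If $u$ vanishes at both poles, then $s=u/w$ satisfies $\|s(w)\|\le C|w|^{-1/2}$ near them, so $s\in L^2$. The equation $\mathcal As=v$ holds where $w\ne0$. It holds everywhere as a distribution, because cutting off the set $|w|<\varepsilon$ produces an error $O(\varepsilon^{1/2})$ against any test section. Near the poles $\mathcal A$ has injective symbol, so $s\in H^2$ and $(u,v)\in\mathcal B$. The claim follows. In particular $\mathcal B$ is closed and
\begin{equation}\label{eq:ZB}
\dim_G(\mathcal Z\ominus\mathcal B)=2\nu_N(D).
\end{equation}

It remains to realize $\mathcal Z\ominus\mathcal B$ as a kernel. Fix a metric on $X$ and unitary connections, and write $T=1+\nabla^*\nabla$ on each bundle. We use the norm $(\|Tu\|^2+\langle Tv,v\rangle)^{1/2}$ on $H^2\oplus H^1$. Orthogonality to $\mathcal B$ then means $\bar wT^2u+\mathcal A^*Tv=0$.

The elliptic operator $Q=d^\nabla+(d^\nabla)^*+i$ on forms with values in $\cE\oplus\cE$ is an isomorphism $H^2\to H^1$ on every $X_N$. Thus each $v$, regarded as a form of degree zero, equals $Q\omega$ for a unique $\omega\in H^2$. So $\mathcal Z\ominus\mathcal B$ is isomorphic to the space of pairs $(u,\omega)\in H^2$ annihilated by
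\begin{align*}
Q_1(u,\omega)&=(1-\Pi_0)Q\omega, & Q_2(u,\omega)&=\mathcal Au-w\Pi_0Q\omega,\\
Q_3(u,\omega)&=\mathcal A'\Pi_0Q\omega, & Q_4(u,\omega)&=\bar wT^2u+\mathcal A^*T\Pi_0Q\omega .
\end{align*}
These operators have orders $(m_1,m_2,m_3,m_4)=(1,1,2,4)$.

Their principal symbols at a covector $\zeta\ne0$ have no common kernel. To see this, let $\mathsf a,\mathsf a'$ be the symbols of $\mathcal A,\mathcal A'$. Since the symbol of $Q$ is invertible, we have to show that
$$
\mathsf au=wv,\qquad \mathsf a'v=0,\qquad \bar w|\zeta|^4u+|\zeta|^2\mathsf a^*v=0
$$
imply $u=0$ and $v=0$. The first two equations give $(u,v)=(ws,\mathsf as)$ for some $s$. This is clear if $w\ne0$. If $w=0$, it holds because the two components of $\mathsf a$ commute and one of them is invertible, so that $\mathsf a$ is injective with range $\ker\mathsf a'$. Pairing the third equation with $s$ now gives $|\zeta|^4|u|^2+|\zeta|^2|v|^2=0$.

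Therefore $\widetilde D=\sum_{j=1}^4Q_j^*T^{4-m_j}Q_j$ is a self-adjoint elliptic operator of order $8$. Its kernel on $X_N$ is the common kernel of the $Q_j$, and \eqref{eq:ZB} completes the proof.
\end{proof}

Applying Proposition \ref{prop:universal} to \eqref{eq:D} gives part (c), and Theorem \ref{thm:realization} is proved.

\subsection{Nilpotent groups}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:abelian}, (i) implies (ii) and (iii).

Assume that $\Gamma$ is not virtually abelian. It has a torsion-free nilpotent subgroup of finite index, which is not abelian. In this subgroup choose $x$ in the second center but not in the center, and $y$ not commuting with $x$. Then $z=[x,y]$ has infinite order and commutes with $x$ and $y$. By Example \ref{ex:heisenberg}, it is compressible in $\Gamma$. Moreover, $\Gamma$ is finitely presented and residually finite. So towers exist and all parts of Theorem \ref{thm:realization} apply.

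Let $0<t<1$. The roots of unity lie in an open set of measure less than $1-t$. Intersecting its complement with a suitable closed arc, we get a closed set $E$ of measure $t$ that contains no root of unity. Each part of Theorem \ref{thm:realization} then gives an operator $D$ and a positive integer $c$, independent of $t$, such that
$$
\nu(D)=c\,(1+t),\qquad \nu_N(D)=c\quad\text{for every normal $N$ of finite index}.
$$
Hence (iii) fails along every tower, and (ii) fails when $t$ is irrational. Parts (b) and (c) give the last two assertions of the theorem.
\end{proof}

The normalized dimensions may also fail to have a limit.

\begin{corollary}\label{cor:diverge}
Let $\Gamma$ be a finitely generated group with a compressible element, and let $(N_i)$ be a tower in $\Gamma$. There are a $\Gamma$-covering of a closed Riemannian manifold and $\lambda>0$ such that the sequence $\nu_{N_i}(\Delta-\lambda)$ diverges.
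\end{corollary}

\begin{proof}
The supports $R_i$ of the measures $\mu_{N_i}$ are increasing finite subgroups of $\T$ whose orders tend to infinity. We choose indices $i_1<i_1'<i_2<i_2'<\cdots$ and open sets $O_j$ inductively.

Given $i_j$, take $i_j'$ with $\#R_{i_j'}\ge j\,\#R_{i_j}$. Let $O_j$ be a finite union of open arcs of measure less than $2^{-j-2}$ that contains $R_{i_j'}\setminus R_{i_j}$ and misses $R_{i_j}$. By equidistribution, there is $i_{j+1}>i_j'$ with $\mu_{N_{i_{j+1}}}(O_1\cup\dots\cup O_j)\le1/2$.

For $E=\T\setminus\bigcup_jO_j$ we have $\mu_{N_{i_j'}}(E)\le1/j$ and $\mu_{N_{i_{j+1}}}(E)\ge1/2$. Now apply Theorem \ref{thm:realization}\,(b).
\end{proof}

\begin{remark}
\

(i) A torsion-free nilpotent group that is virtually abelian is abelian. So, for a finitely generated torsion-free nilpotent group, the numbers $\nu(D)$ are all integers if the group is abelian, and contain an interval otherwise.

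(ii) By Examples \ref{ex:heisenberg} and \ref{ex:exponential}, questions (A) and (L) also have negative answers for lattices of Sol, for $BS(1,n)$ with $n\ge2$, and for every subgroup of finite index in $SL_n(\Z)$ with $n\ge3$.

(iii) Our manifolds have large dimension, and we have not tried to reduce it. Parts (b) and (c) of Theorem \ref{thm:realization} use different manifolds. We do not know whether a Laplace--Beltrami operator can behave in this way on a universal covering with nilpotent deck group.
\end{remark}

\end{document}
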